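\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\haus}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Wid}{W^{1,p}_{\id}}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1. #2.}\par\nobreak}

\title[Links and limits of Sobolev homeomorphisms]{Links characterize the limits of Sobolev homeomorphisms in $\R^3$ for $p<2$}
\author{Claude}
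\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we characterize the deformations that are limits of Sobolev homeomorphisms in dimension three for $1\le p<2$, that is, below the threshold $p=n-1$. A mapping in $W^{1,p}$ with positive Jacobian and identity boundary values is a weak limit of homeomorphisms if and only if it is a strong limit of diffeomorphisms. This happens exactly when it preserves the type of almost every link, up to an arbitrarily small uniform error. We obtain an intrinsic class of deformations in which Neohookean energies attain their minimum. We also show that preserving linking numbers is not enough.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask which mappings are admissible in three-dimensional Nonlinear Elasticity when the growth exponent is smaller than two. Let $\Omega\subseteq\R^3$ be a bounded Lipschitz domain. A deformation is a mapping $f\colon\Omega\to\R^3$ with $J_f>0$ a.e., and our model energy is
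$$
E(f)=\int_\Omega\bigl(|Df|^p+\varphi(J_f)\bigr)\,dx,
$$
where
\begin{equation}\label{phi}
\varphi\colon(0,\infty)\to(0,\infty)\text{ is convex},\qquad \lim_{t\to0+}\varphi(t)=\lim_{t\to\infty}\frac{\varphi(t)}t=\infty .
\end{equation}

The direct method, brought to this subject by Ball \cite{Ball}, needs a form of injectivity that survives weak convergence. For $p>3$ one has the condition of Ciarlet and Ne\v cas \cite{CN}. For $p>2$ there is the $(INV)$ condition of M\"uller and Spector \cite{MS}, which Conti and De Lellis \cite{CDL} extended to $p=2$. It is based on the degree of $f$ on spheres and has no meaning for $p<2$. Campbell, Dole\v zalov\'a and Hencl \cite{CDH} reached the range $1<p<2$ by admitting the weak limits of Sobolev homeomorphisms with bounded energy, and they proved that $E$ has a minimizer among them. This definition gives no way to tell from a mapping itself whether it is admissible.

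In the plane such limits are well understood. Iwaniec and Onninen \cite{IO} showed for $p\ge2$ that weak limits of homeomorphisms are strong limits. De Philippis and Pratelli \cite{DPP} proved this for all $p\geq 1$ and characterized the limits by a no-crossing condition on curves (see also \cite{Ca}). In space it is known that a weak limit satisfies $J_f\ge0$ a.e.\ \cite{HO}, and that it is injective a.e.\ if $J_f>0$ a.e.\ \cite{BHZ}. Both proofs use linking numbers, following Hencl and Mal\'y \cite{HM}. The lack of a characterization is pointed out in \cite{CDH}, and the equality of the weak and strong closures is the subject of \cite[Open problems 7 and 8]{H}. That equality fails for $p=2$ by \cite{DHM}. The recent preprint \cite{OAI} solves the related Ball--Evans problem for $1\le p\le 2$: a mapping that is itself a $W^{1,p}$ homeomorphism in $\R^3$ is a strong limit of diffeomorphisms.

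We write $\Wid=\id+W^{1,p}_0(\Omega,\R^3)$ and extend these mappings by the identity outside $\Omega$. By $\Hom$ we denote the homeomorphisms of $\R^3$ that equal the identity outside $\Omega$, and by $\Diff$ the $C^\infty$ diffeomorphisms that equal the identity outside a compact subset of $\Omega$. A \emph{link} is a finite union of pairwise disjoint, piecewise smooth, simple closed curves in $\R^3$. We understand ``almost every link'' in the sense of Fuglede \cite{Fu}. A \emph{weight} is an integrable Borel function $\rho\colon\R^3\to[0,\infty]$ that vanishes outside $\Omega$, and a union of curves $\Gamma$ is \emph{admissible} for $\rho$ if $\int_\Gamma\rho\,d\haus<\infty$.

\begin{definition}
A mapping $f\in\Wid$ \emph{preserves links} if there is a weight such that for every admissible link $L$ and every $\eps>0$ there is $g\in\Hom$ with
$$
|g-f|<\eps\quad\haus\text{-a.e.\ on }L.
$$
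\end{definition}

In words, an arbitrarily small perturbation turns $f(L)$ into a link of the same type as $L$. The perturbation allows for strands that touch. The homeomorphism $g$ need not be Sobolev, it may depend on $L$, and nothing is asked of it in $\Omega\setminus L$. Our main result says that this one-dimensional topological condition is the only obstruction to approximation.

\begin{thm}\label{main}
Let $1\le p<2$ and let $f\in\Wid$ satisfy $J_f>0$ a.e. The following are equivalent.
\begin{enumerate}[(i)]
\item $f$ preserves links.
\item There are $f_k\in\Hom\cap\Wid$ with $f_k\rightharpoonup f$ weakly in $W^{1,p}(\Omega,\R^3)$.
\item There are $u_k\in\Diff$ with $u_k\to f$ strongly in $W^{1,p}(\Omega,\R^3)$.
\end{enumerate}
\end{thm}

No bound on $\varphi(J_{f_k})$ is assumed, and $f$ may be discontinuous and open cavities. Boundary values given by a diffeomorphism $f_0$ of $\R^3$ are covered by passing to $f_0^{-1}\circ f$.

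Given $\varphi$ and a constant $C_0>E(\id)$, the class $\overline{\mathcal H^{1,p}_{\id}}^{\,w}$ of \cite{CDH} consists of the weak limits of sequences $f_k\in\Hom\cap\Wid$ that satisfy the Lusin $(N)$ condition and $E(f_k)\le C_0$. Theorem~\ref{main} lets us replace it by the class
$$
\mathcal A=\Bigl\{f\in\Wid:\ f\text{ preserves links},\ J_f>0\text{ a.e.},\ \int_\Omega J_f=|\Omega|\Bigr\},
$$
which involves neither $\varphi$ nor $C_0$.

\begin{thm}\label{model}
Let $1<p<2$.
\begin{enumerate}[(a)]
\item A mapping belongs to $\mathcal A$ if and only if it belongs to $\overline{\mathcal H^{1,p}_{\id}}^{\,w}$ for some $\varphi$ satisfying \eqref{phi} and some $C_0$.
\item For every $\varphi$ satisfying \eqref{phi}, the sublevel sets of $E$ in $\mathcal A$ are weakly sequentially compact. In particular $E$ attains its minimum on $\mathcal A$.
\end{enumerate}
\end{thm}

The linking numbers used in \cite{HM,HO,BHZ} cannot replace link types.

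\begin{thm}\label{example}
Let $\Omega$ be a ball. There are a circle $c\subseteq\Omega$ and a mapping $f$, lying in $\Wid$ for all $p<2$, with the following properties. Outside $c$ it is smooth and injective with $J_f>0$, and it preserves the linking number of any two disjoint closed curves that avoid $c$. However, $f$ is not a weak limit of mappings from $\Hom\cap W^{1,1}_{\id}$.
\end{thm}

The substance of Theorem~\ref{main} is the implication (i)$\Rightarrow$(iii). As in \cite{DPP} we restrict $f$ to a grid and count how often its image crosses a much finer grid in the target. Crossing counts and radial collapse of cells are used in dimension three in \cite{OAI}, and radial collapse is familiar from the work of Bethuel \cite{Be}. The new difficulty is that we control no surfaces, and that uniform closeness on a curve does not control its length. The image of an edge under $g$ may carry a chain of tiny crochet stitches, so that it crosses each transversal disc three times. Cutting the chain may change the link type.

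Lemma~\ref{cover} overcomes this. We lift $g$ to the infinite cyclic cover of the complement of a small ring around the edge, and we close off the chain using the other sheets of the cover, compressed into a thin layer. The idea of unwrapping a homeomorphism and compressing it back comes from Kirby's torus trick \cite{Ki}. The same lemma welds the components of a link into a grid.

We do not treat limits whose Jacobian vanishes on a set of positive measure, and we do not claim that $E(u_k)\to E(f)$ for a prescribed $\varphi$.

\section{Preliminaries}

By $X(s)$ we denote the closed $s$-neighborhood of $X\subseteq\R^3$ in the maximum norm. For matrices we use the operator norm. Diffeomorphisms are $C^\infty$ unless stated otherwise, and $C$ is a constant that depends only on $p$ unless stated otherwise. A \emph{grid} with step $h$ is the $1$-skeleton of a tiling of $\R^3$ by translates of $[0,h]^3$. We speak of its vertices, edges, lines, squares and cubes.

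\subsection{Restrictions to curves}

Let $f\in\Wid$. Choose $\psi_j\in C^\infty_c(\Omega,\R^3)$ converging to $f-\id$ so fast that
$$
\rho_f=\sum_j\bigl(|\psi_{j+1}-\psi_j|+|D\psi_{j+1}-D\psi_j|\bigr)
$$
is integrable, and use the pointwise limits to represent $f$ and $Df$. On every curve admissible for $\rho_f$ the mapping $f$ is absolutely continuous and its derivative is given by $Df$ (see \cite{Fu}). If $f$ preserves links, we always take its weight $\rho\ge\rho_f$.

Let $\gamma\colon[0,1]\to\R^3$ be absolutely continuous, let $\xi$ be an affine function, and let $n(c)$ be the number of points in $\{\xi\circ\gamma=c\}$. Then
\begin{equation}\label{banach}
\int_\R n(c)\,dc=\int_0^1|(\xi\circ\gamma)'|.
\end{equation}
For a.e.\ $c$ this level set is finite, misses a given null set, and contains only points where $(\xi\circ\gamma)'\ne0$. We call such levels \emph{generic}. Moreover,
\begin{equation}\label{riemann}
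\lim_{\delta\to0}\frac1\delta\int_0^\delta\Bigl|\delta\sum_{k\in\Z}n(c+k\delta)-\int_\R n\Bigr|\,dc=0.
\end{equation}
Indeed, this holds for continuous functions with compact support, and the expression is at most $2\|n\|_{L^1}$.

\subsection{Topology in dimensions two and three}

All curves and surfaces in our topological arguments are tame. We use the isotopy extension theorem and the following classical results.

\begin{thm}[Moise \cite{Mo}, Munkres \cite{Mu}]\label{smooth}
Let $g$ be a homeomorphism of $\R^3$ which is a diffeomorphism near a closed set $X$ with bounded complement. Then $g$ is a uniform limit of diffeomorphisms that agree with $g$ near $X$.
\end{thm}

\begin{thm}\label{top}
\begin{enumerate}[(a)]
\item \textup{(Alexander, see \cite{Mo}.)} A tame $2$-sphere in $\R^3$ bounds a ball.
\item \textup{(Waldhausen \cite[Section 3]{Wa}.)} A tame torus in $T^2\times\R$ which separates the two ends is ambient isotopic to $T^2\times\{0\}$.
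\item \textup{(Baer, Epstein \cite{Ep}.)} A homeomorphism of the torus, or of the sphere with at least three punctures, that is homotopic to the identity is isotopic to it.
\end{enumerate}
\end{thm}

\subsection{Weak convergence of Jacobians}

The next result is a special case of \cite[Theorem 3.2 and Corollary 3.3]{CDH}. We need it only for Theorem~\ref{model}.

\begin{thm}\label{CDH}
Let $p>1$ and let $\varphi$ satisfy \eqref{phi}. Let $f_k\in\Hom\cap\Wid$ satisfy the Lusin $(N)$ condition, $\sup_kE(f_k)<\infty$ and $f_k\rightharpoonup f$ in $W^{1,p}$. Then $J_f>0$ a.e., $J_{f_k}\rightharpoonup J_f$ in $L^1(\Omega)$ and $\int_\Omega J_f=|\Omega|$.
\end{thm}

\subsection{Radial diffeomorphisms}

In the next two proofs the cube under consideration is centered at $0$. By $\|\cdot\|$ we denote a norm, smooth away from $0$, whose closed unit ball $Q'$ lies in the interior of the cube and is close to it. A suitable multiple of the $\ell^q$ norm with large even $q$ will do. A \emph{radial} mapping has the form $y\mapsto\psi(\|y\|)\,y/\|y\|$.

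\begin{lemma}\label{tight}
Let $Q$ be a cube of side $\delta$. Let $\gamma_1,\dots,\gamma_m$ be smooth arcs that meet $\partial Q$ transversally, at interior points of its faces and not at their endpoints. For every $\eta>0$ there is a diffeomorphism $\Psi$, supported in $\inte Q$, such that
$$
\haus\bigl(\Psi(\gamma_i\cap Q)\bigr)\le C\delta\,\#(\gamma_i\cap\partial Q)+\eta\quad\text{for all }i.
$$
\end{lemma}

\begin{proof}
Choose $Q'$ so that each arc crosses $\partial Q'$ transversally, as many times as it crosses $\partial Q$, and has length less than $\eta/2$ in $Q\setminus Q'$. Let $\Psi$ be a radial diffeomorphism with $\psi(s)=\kappa s$ for $s\le1-\kappa$ and $\psi(s)=s$ for $s\ge1$. As $\kappa\to0$, the images of the parts in $\{\|y\|\le1-\kappa\}$ have length tending to zero. In the remaining collar there is one short piece for each crossing. The norm is monotone on it, so its image has length at most $C\delta+o(1)$.
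\end{proof}

\begin{lemma}\label{fill}
Let $1\le p<2$, let $R$ be a finite union of cubes of a grid with step $h$, and let $g$ be a diffeomorphism that is affine on every square in $\partial R$. Then there is a diffeomorphism $\Phi$, supported in $\inte R$, such that
$$
\int_R|D(g\circ\Phi)|^p\le Ch^{3-p}\sum_{e\subseteq R}\haus(g(e))^p,
$$
where the sum runs over the edges in $R$.
\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $h$ and dimension $d\in\{2,3\}$, and let $v$ be smooth on $Q$. Since $p<d$, the mapping equal to $y/\|y\|$ on $Q'$ and to the identity elsewhere is a $W^{1,p}$ limit of radial diffeomorphisms $\beta$ supported in $Q'$. Letting $Q'\to Q$ we obtain
\begin{equation}\label{cone}
\inf_\beta\int_Q|D(v\circ\beta)|^p\le Ch\int_{\partial Q}|D_\tau v|^p,
\end{equation}
where $D_\tau$ is the tangential derivative. On an edge $e$, reparametrization with almost constant speed gives a compactly supported diffeomorphism $\beta$ of the open edge with
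$$
\int_e|(g\circ\beta)'|^p\le2h^{1-p}\haus(g(e))^p.
$$

In each case $\beta$ is joined to the identity by the isotopy $\beta_s=(1-s)\id+s\beta$. Thus it extends to $\R^3$ by $(y,w)\mapsto(\beta_{\chi(w)}(y),w)$, where $\chi$ is a narrow bump function of the normal variables. The extension does not move any other cell of the same or lower dimension. We precompose $g$ with such mappings, first for all open edges in $\inte R$, then for the open squares in $\inte R$, and finally for the cubes. Cells in $\partial R$ need no correction, because $g$ is affine on them. Two applications of \eqref{cone} give the estimate.
\end{proof}

\section{Mappings that preserve links}

We begin with the implication (ii)$\Rightarrow$(i), which needs no assumption on the Jacobian.

\begin{prop}\label{nec}
If $f_k\in\Hom\cap W^{1,1}_{\id}$ and $f_k\rightharpoonup f$ in $W^{1,1}$, then $f$ preserves links.
\end{prop}

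\begin{proof}
By the theorems of Dunford--Pettis and de la Vall\'ee Poussin there is an increasing superlinear function $\omega$ with $\omega(0)=0$ such that the functions $v_k=\omega(|D(f_k-\id)|)$ are equiintegrable. Passing to a subsequence, we may assume that $v_k$ converge weakly in $L^1$ and that $\sum_k\|f_k-f\|_{L^1}<\infty$. Mazur's lemma gives convex combinations $w_j$ of $\{v_k:k\ge j\}$ with $\sum_j\|w_{j+1}-w_j\|_{L^1}<\infty$. Put
$$
\rho=\sup_jw_j+\sum_k|f_k-f|+\sum_kc_k\rho_{f_k},
$$
with $c_k>0$ so small that $\rho$ is integrable. We also set $\rho=\infty$ on the null set where some $f_k$ differs from its representative of Section~2.1.

Let $L$ be admissible. For every $j$ there is $k_j\ge j$ with $\int_Lv_{k_j}\le\int_L\rho$, so the mappings $f_{k_j}$ are equicontinuous on $L$. They converge to $f$ in $L^1(L)$. Hence they converge uniformly to a mapping that equals $f$ a.e.\ on $L$.
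\end{proof}

In the rest of this section $f$ preserves links with weight $\rho$, and $J_f>0$ a.e. We denote by $G_1$ the set of Lebesgue points of $Df$ and $\rho$ at which $J_f>0$, and we put
$$
a_x(y)=f(x)+Df(x)(y-x).
$$

\begin{lemma}\label{blow}
Let $x\in G_1$, let $\Gamma$ be a connected finite union of segments and let $Z\subseteq\R^3$ be a bounded open set. Then $\Gamma_{r,z}=x+r(\Gamma+z)$ is admissible for a.e.\ $z\in Z$, and
$$
\lim_{r\to0}\frac1r\int_Z\Bigl(\sup_{\Gamma_{r,z}}|f-a_x|+\int_{\Gamma_{r,z}}|Df-Df(x)|\,d\haus\Bigr)dz=0.
$$
\end{lemma}

\begin{proof}
Fix $v\in\Gamma$ and let $\Gamma'_{r,z}$ be the union of $\Gamma_{r,z}$ and the segment from $x$ to $x+r(v+z)$. For a Borel function $w\ge0$, Fubini's theorem and polar coordinates give
$$
\int_Z\int_{\Gamma'_{r,z}}w\,d\haus dz\le C'\int_{B(x,C'r)}\frac{w(y)}{|y-x|^2}\,dy,
$$
where $C'$ depends on $\Gamma$ and $Z$. The right-hand side is finite for $w=\rho$, and it is $o(r)$ for $w=|Df-Df(x)|$. Since $f-a_x$ vanishes at $x$, its supremum on an admissible $\Gamma'_{r,z}$ is at most the integral of $|Df-Df(x)|$.
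\end{proof}

The next argument is the one used in \cite{BHZ}.

\begin{lemma}\label{inj}
The mapping $f$ is injective on $G_1$.
\end{lemma}

\begin{proof}
Suppose that $x\ne x'$ lie in $G_1$ and $f(x)=f(x')$. Take polygons $\Gamma,\Gamma'$ with linking number one. Apply Lemma~\ref{blow}, with $Z$ a small ball around $0$, to $Df(x)^{-1}\Gamma$ at $x$ and to $Df(x')^{-1}\Gamma'$ at $x'$. For small $r$ we obtain two admissible polygons lying in disjoint balls, whose images are so close to $f(x)+r\Gamma$ and $f(x)+r\Gamma'$ that they have linking number one. A homeomorphism close to $f$ on these polygons would link two unlinked curves, which is impossible.
\end{proof}

By the theorems of Lusin and Whitney, $G_1$ is exhausted up to a null set by compact sets $P$ on which $f$ and $Df$ agree with $F$ and $DF$ for some $F\in C^1$ (see \cite[Section 6.6]{EG}). By Lemma~\ref{inj} and the inverse function theorem, $F$ is bi-Lipschitz on a neighborhood of $P$.

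We call $x\in G_1$ a \emph{good point} if the partial derivatives of $f$ at $x$ exist and equal the columns of $Df(x)$, and if for some $\lambda>0$
\begin{equation}\label{far}
\int_{\{|f-f(x)|<s\}\setminus B(x,\lambda s)}|Df|=o(s^3)\quad\text{as }s\to0.
\end{equation}
The set of good points is denoted by $G$.

\begin{lemma}\label{good}
Almost every point is good. If $x\ne x'$ are good, then almost every line through $x$ is admissible and its image does not contain $f(x')$.
\end{lemma}

\begin{proof}
Let $P$ be as above. By Lemma~\ref{inj} the Radon measure
$$
\nu(A)=\int_{f^{-1}(A)\setminus P}|Df|
$$
vanishes on $f(P)$. Hence $\nu(B(y,s))=o(s^3)$ for a.e.\ $y\in f(P)$. As $f$ is bi-Lipschitz on $P$, this gives \eqref{far} for a.e.\ $x\in P$. The condition on partial derivatives holds a.e.\ by absolute continuity on lines.

Almost every line through $x$ is admissible, since $\rho(y)|y-x|^{-2}$ is integrable. Suppose that the images of a set of these lines of positive measure contain $f(x')$. Then for some $\eta>0$ a set of positive measure of them also miss $B(x',\eta)$ and satisfy $|f-f(x')|>\eta$ in $B(x,\eta)$. For $s<\eta$ the image of each such line has length at least $s$ in $B(f(x'),s)$. Integrating in polar coordinates around $x$, we find that the integral in \eqref{far} for $x'$ is at least a positive multiple of $s$. This is a contradiction.
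\end{proof}

\section{Straightening of homeomorphisms}

This section is purely topological.

\subsection{Straightening on a disc}

Let $\Delta=[-1,1]^2\times\{0\}$, let $\partial\Delta$ be its boundary curve, and put
$$
V=(\partial\Delta)(\tfrac14),\qquad\Delta_0=[-\tfrac34,\tfrac34]^2\times\{0\},\qquad W=(\R^3\cup\{\infty\})\setminus\inte V.
$$
Both $V$ and $W$ are solid tori, and $\Delta_0$ is a meridian disc of $W$.

\begin{lemma}\label{cover}
Let $\ell_1,\dots,\ell_k$ be disjoint lines that miss $V$ and cross $\Delta_0$ transversally, and let $I$ be a union of compact segments, one in each line. Let $Y$ be a closed set containing $\bigcup_i\ell_i\setminus I$ and the complement of some ball. Assume that every bounded component of $Y$ is a closed curve which has nonzero linking number with a closed curve in the unbounded component. Let $g$ be an orientation-preserving homeomorphism of $\R^3$ such that
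\begin{enumerate}[(a)]
\item $Y$ and $g(Y)$ miss $\Delta\cup V$, and $g(I)$ misses $V$;
\item for some translate $\mu\subseteq\inte V$ of $\partial\Delta$, the curve $g(\mu)$ lies in $\inte V$ and $g|_\mu$ is homotopic in $V$ to the inclusion.
\end{enumerate}
Then for every neighborhood $O$ of $\Delta_0$ there is a homeomorphism $g'$ of $\R^3$ with
$$
g'=g\text{ on }Y,\qquad g'(V)=V,\qquad g'(I)\subseteq g(I)\cup O,
$$
which is the identity on a neighborhood of $\Delta_0$ in $W$.
\end{lemma}

\begin{proof}
We add $\infty$ to $Y$ and work in $S^3$.

\step{1}{Choose coordinates in $W$}
Cutting $W$ along $\Delta_0$ gives a ball, which we regard as the complement of a thin neighborhood of $\Delta\cup V$. A deformation supported near $V$ turns this neighborhood into a convex body. The boundaries of its dilates cross the $2k$ remaining half-lines transversally. Hence these half-lines are vertical in a collar of the ball, and by joining their ends far away, inside $Y$, we can produce any tangle in the ball. We choose the trivial braid. This gives disjoint closed curves $c_1,\dots,c_k\subseteq Y\cup I$ whose union contains $I$, and an identification
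$$
W=\DD\times(\R/\Z),\qquad\Delta_0=\DD\times\{0\},\qquad c_i=\{w_i\}\times(\R/\Z),
$$
where $\DD$ is a closed disc.

\step{2}{Make $g$ the identity on $V$}
The curves $\mu$ and $c_1$ form a Hopf link, so their complement is $T^2\times\R$. By (a) and (b) the torus $g^{-1}(\partial V)$ separates them. By Theorem~\ref{top}(b), $g^{-1}(V)$ is a tubular neighborhood of $\mu$, and so is $V$. Both miss $Y\cup I$, and both can be shrunk onto a common thin tube around $\mu$ by isotopies that fix $\mu\cup Y\cup I$. Precomposing $g$ with the resulting homeomorphism, we may assume that $g(V)=V$.

Now $g$ preserves the kernels of $H_1(\partial V)\to H_1(V)$ and $H_1(\partial V)\to H_1(W)$. It acts trivially on $H_1(V)$ by (b), and it preserves the orientation of $\partial V$. Therefore it acts trivially on $H_1(\partial V)$, and $g|_{\partial V}$ is isotopic to the identity. After a change in a thin collar of $\partial V$, and a redefinition inside $V$, we have $g=\id$ on $V$. None of this changes $g$ on $Y\cup I$.

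\step{3}{Lift to the infinite cyclic cover}
Let $\tilde g$ be a lift of $g|_W$ to $\DD\times\R$. It commutes with integer vertical translations, and it is such a translation on $\partial\DD\times\R$. We identify $Y$ with its lift in $\DD\times(0,1)$.

Since $g(Y)$ misses $\Delta_0$, each component of $Y$ is mapped by $\tilde g$ into one sheet $\DD\times(j,j+1)$. Curves in different sheets have linking number zero, so all components are mapped into the same sheet. Hence we can choose the lift and $\eta>0$ so that
$$
Y\cup\tilde g(Y)\subseteq\DD\times[\eta,1-\eta]
$$
and so that the projection of $\DD\times[-\eta,\eta]$ lies in $O$. Choose $m\ge1$ and then $m'$ with
$$
\DD\times[0,1]\subseteq\tilde g(\DD\times[-m,m])\subseteq\DD\times(-m',m').
$$
By Theorem~\ref{top}(a), the region between $\tilde g(\DD\times\{m\})$ and $\DD\times\{m'\}$ is a ball, and likewise at the lower end. A homeomorphism between the boundaries of two balls extends by coning. Thus the restriction of $\tilde g$ to $\DD\times[-m,m]$ extends to a homeomorphism
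$$
\Theta\colon\DD\times[-m-2,m+2]\to\DD\times[-m'-1,m'+1]
$$
which is a vertical translation near each end and has the form $(w,\theta)\mapsto(w,\theta'(\theta))$ on the lateral boundary.

\step{4}{Compress back to one sheet}
Let $\kappa_1\colon[-m-2,m+2]\to[0,1]$ and $\kappa_2\colon[-m'-1,m'+1]\to[0,1]$ be increasing homeomorphisms that are the identity on $[\eta,1-\eta]$ and translations near the endpoints. Put
$$
g'=(\id\times\kappa_2)\circ\Theta\circ(\id\times\kappa_1)^{-1}.
$$
This is a homeomorphism of $\DD\times[0,1]$ that equals the identity near both ends. It descends to a homeomorphism of $W$ that is the identity near $\Delta_0$. On $\partial W$ it is isotopic to the identity, so it extends over $V$. Clearly $g'=g$ on $Y$.

Let $x\in I$ and $\tilde x=(\id\times\kappa_1)^{-1}(x)$. As the curves $c_i$ are vertical, $\tilde x$ projects to a point $y\in Y\cup I$. If $\Theta(\tilde x)\notin\DD\times[\eta,1-\eta]$, then $g'(x)\in O$. Otherwise $\Theta(\tilde x)=\tilde g(\tilde x)$ and $g'(x)=g(y)$. If $y\in I$ we are done. If $y\in Y$, then $\tilde x$ is the lift of $y$ in $\DD\times[\eta,1-\eta]$, because the other lifts are mapped into other sheets. Then $y=x\in I$.
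\end{proof}

\subsection{Straightening on spheres}\label{shells}

Let $K$ be a grid with step $h$, and let $K^*=K+(\frac h2,\frac h2,\frac h2)$ be the dual grid. A \emph{block} is a cube $Q$ that is a union of grid cubes. Its \emph{legs} are the edges with exactly one endpoint in $Q$. A \emph{shell} of $Q$ with parameter $\tau\in(\frac h3,\frac{2h}3)$ is the boundary $S$ of a smooth convex body obtained from $Q(\tau)$ by rounding its edges and corners within distance $h/100$. The shell meets $K$ once in each leg. It meets each square in at most one arc and each cube in at most one disc.

The \emph{cage} of $Q$ is the connected graph $K^*\cap\partial Q(h/2)$. Push it onto $S$ along the rays that issue from the nearest points of $Q$. The tracks lie in $Q(2h/3)$, at distance more than $h/4$ from $K$, and $S\setminus K$ deformation retracts onto the resulting graph. Now $\R^3\setminus K$ retracts onto $K^*$, and $K^*$ retracts onto any connected subgraph. Consequently
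\begin{equation}\label{retract}
\text{the inclusion }S\setminus K\to\R^3\setminus K\text{ has a left homotopy inverse.}
\end{equation}

The next proof follows the normalization procedure of Kneser and Haken.

\begin{lemma}\label{sphere}
Let $Q_1,\dots,Q_m$ be blocks at mutual distance at least $2h$ in the maximum norm, with shells $S_j$, and let $S=\bigcup_jS_j$. Let $U\supseteq\bigcup_jQ_j(h)$ be the interior of a finite union of grid cubes. Let $\iota\colon S\to U$ be a smooth embedding transversal to $K$. Assume that
\begin{enumerate}[(a)]
\item $\iota^{-1}(K)=S\cap K$, and $\iota(S\cap e)$ is an interior point of $e$ for every leg $e$;
\item $\iota|_{S\setminus K}$ is homotopic to the inclusion in $\R^3\setminus K$.
\end{enumerate}
Then $\iota$ extends to a homeomorphism $\Xi$ of $\R^3$ that is supported in $U$, maps every edge onto itself, and is a diffeomorphism outside an arbitrarily thin neighborhood of $S$.
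\end{lemma}

\begin{proof}
We move $\Sigma=\iota(S)$ by smooth isotopies that are supported in $U$ and preserve every edge. First we make it transversal to the squares. The boundary of a square contains either no point or two points of $\Sigma$. So $\Sigma$ meets the square in circles and at most one arc.

Suppose that there is a circle $c$. Choose it innermost in its square, so that it bounds there a disc $d\subseteq U$ whose interior misses $\Sigma$. Let $\Sigma_j$ be the sphere containing $c$. The parts of $K$ inside and outside $S_j$ are connected. Hence for any two legs of $Q_j$ there is a closed curve in $K$ that crosses $\Sigma_j$ exactly twice, once in each of them. This curve misses $d$, so its linking number with $c$ is zero. It follows that $c$ does not separate the points of $\Sigma_j\cap K$, and thus it bounds a disc $d'\subseteq\Sigma_j\setminus K$.

The sphere $d\cup d'$ bounds a ball. This ball misses the unbounded connected set $K\cup(\R^3\setminus U)$. It also misses $\Sigma\setminus d'$, since every component of that set meets $K$. Pushing $d'$ across the ball and slightly past $d$ reduces the number of circles. So we may assume that there are none.

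Now $\Sigma$ and $S$ meet the same edges, and in each square they consist of arcs joining the same edges. Thus $\Sigma$ meets the boundary of a cube in one closed curve if $S$ does, and not at all otherwise. No sphere of $\Sigma$ lies inside a cube. Therefore the part of $\Sigma$ in a cube is empty or is a planar surface with one boundary curve, that is, a disc. We move $\Sigma$ onto $S$ first along the edges, then in the squares, and then in the cubes, using Theorem~\ref{top}(a).

After these isotopies $\iota$ is a homeomorphism of each $S_j$ that fixes $S_j\cap K$ and still satisfies (b). By \eqref{retract} it is homotopic to the identity in $S_j\setminus K$, and by Theorem~\ref{top}(c) it is isotopic to the identity there. Using this isotopy we extend it to a homeomorphism supported in a thin collar of $S_j$ in which the legs are vertical. Composing with the inverse of the earlier isotopies gives $\Xi$.
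\end{proof}

\section{Approximation by diffeomorphisms}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (iii)$\Rightarrow$(ii) is trivial and (ii)$\Rightarrow$(i) is Proposition~\ref{nec}. Assume (i) and fix $\eps>0$. After the reduction in Step~1 we construct $u\in\Diff$ with $\int_\Omega|Du-Df|^p\le C\eps$. By the Poincar\'e inequality this proves (iii).

\step{1}{Move away from the boundary}
Since $\Omega$ is Lipschitz, there is a smooth compactly supported vector field that points strictly into $\Omega$ along $\partial\Omega$. Its flow $\Phi_s$ maps $\overline\Omega$ into $\Omega$ for small $s>0$. The mappings $\Phi_s\circ f\circ\Phi_s^{-1}$ preserve links, have positive Jacobian, and converge to $f$ in $W^{1,p}$. So we may assume that $f$, and all the homeomorphisms provided by (i), equal the identity outside a compact set $\Omega_0\subseteq\Omega$.

Any finite family of disjoint lines can be closed up to a link far from $\Omega$. In particular, on every admissible line $f$ maps points of $\Omega_0$ into $\Omega_0$.

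\step{2}{Choose the grid and the blocks}
Choose a compact set $P\subseteq G\cap\Omega$ and a mapping $F\in C^1$ as in Section~3, with $f(P)\subseteq\Omega$ and $\int_{\Omega\setminus P}|Df|^p<\eps$. Put $\Lambda=1+\max_P|Df|$ and fix an integer $M\ge4$ with $\Lambda^p|\Omega|<\eps M$.

For $h>0$ let $t$ be uniformly distributed in $[0,Mh)^3$. Let $K$ and $K'$ be the grids with steps $h$ and $h/2$ that have a vertex at $t$. Note that $K\cup K^*\subseteq K'$. We consider the blocks
$$
t+Mhz+[0,(M-2)h]^3,\qquad z\in\Z^3.
$$
We say that $x\in P$ is \emph{successful} if it lies in one of these blocks $Q$ and $\hat f=a_x^{-1}\circ f$ satisfies
\begin{gather}
|\hat f-\id|<\frac h{100}\quad\text{on }K'\cap Q(h),\label{B1}\\
\int_{K\cap Q(h)}|D(\hat f-\id)|\,d\haus<\frac h{100},\label{B2}\\
\hat f(K\setminus Q(h))\cap Q(3h/4)=\emptyset.\label{B3}
\end{gather}

We claim that for each $x\in P$ the probability that $x$ lies in a block but is not successful tends to $0$ as $h\to0$. Put $s=4M\Lambda h$, so that $a_x(Q(h))\subseteq B(f(x),s/2)$, and take $\lambda\ge1$ from \eqref{far}. By Lemma~\ref{blow}, with probability tending to $1$ we have \eqref{B2}, and the inequality in \eqref{B1} holds on all of $K'\cap B(x,\lambda s)$.

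If \eqref{B3} then fails, some point of $K\setminus B(x,\lambda s)$ is mapped into $B(f(x),s/2)$. This point starts a half-line in $K$ which misses $B(x,\lambda s)$ and whose image goes to infinity. Therefore
$$
\int_{K\cap Z}|Df|\,d\haus\ge\frac s2,\qquad\text{where }Z=\{|f-f(x)|<s\}\setminus B(x,\lambda s).
$$
The expectation of the left-hand side is $3h^{-2}\int_Z|Df|=o(h)$, and the claim follows.

A given point lies in no block with probability at most $6/M$. The expectation of $h^2\int_{K\cap\Omega\setminus P}|Df|^p$ is less than $3\eps$. Let $Q_1,\dots,Q_m$ be the blocks that contain a successful point. For each of them choose such a point $x_j$ and write $a_j=a_{x_j}$. By dominated convergence and Markov's inequality, for every small $h$ there is a set of $t$ of positive measure for which
\begin{equation}\label{small}
h^2\int_{K\cap\Omega\setminus P}|Df|^p\,d\haus\le C\eps,\qquad\Lambda^p\Bigl|P\setminus\bigcup_jQ_j\Bigr|\le C\eps.
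\end{equation}

Let $U$ be the interior of the union of those grid cubes whose $2h$-neighborhoods lie in $\Omega$. We fix $h$ so small that, for every $t$, the following hold.
\begin{itemize}
\item $\Lambda^p|P(Mh)\setminus P|<\eps$, and $|\Omega|\,|Df-Df(x_j)|^p<\eps$ on $P\cap Q_j$.
\item The sets $\Omega_0$, $Q_j(h)$ and $a_j(Q_j(h))$ have distance more than $h$ from $\R^3\setminus U$.
\item The sets $a_j(Q_j(2h/3))$ are pairwise disjoint.
\end{itemize}
The last property holds because $F$ is bi-Lipschitz near $P$ and $|F-a_j|=o(h)$ on $Q_j(h)$, uniformly in $j$.

Almost every $t$ also has the following properties.
\begin{enumerate}[(K1)]
\item Every line of $K'$ is admissible, and $\haus$-a.e.\ point of it is good.
\item For every line $\ell$ of $K'$, the function $z\mapsto\sup_{y\in\ell}|f(y+z)-f(y)|$, defined for $z\perp\ell$, has approximate limit $0$ at $z=0$.
\item Every vertex $v$ of $K'$ is good, and it is the only point of $K'$ with image $f(v)$.
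\end{enumerate}
Property (K1) follows from Fubini's theorem. Property (K2) holds because the restrictions of $f-\id$ to parallel lines form a measurable function with values in a separable Banach space, and such a function is approximately continuous a.e. For (K3), fix a line $\ell$ and a vertex $v$, and move $t$ parallel to $\ell$. The set $f(\ell\setminus G)$ does not change and has zero length. The vertex moves along a line on which $f$ has nonzero derivative a.e. So for a.e.\ position we have $v\in G$ and $f(v)\notin f(\ell\setminus G)$, and Lemma~\ref{inj} applies.

We fix $t$ satisfying \eqref{small} and (K1)--(K3). Let $R$ be the closure of $U(h)\setminus\bigcup_jQ_j$, which is a union of grid cubes in $\Omega$. For an edge $e\subseteq R$ of $K$ put
$$
l_e=\int_e|Df|\,d\haus+\begin{cases}\Lambda h&\text{if $e$ meets some }Q_j,\\0&\text{otherwise.}\end{cases}
$$
At most $C|\Omega|/(Mh^3)$ edges of $R$ meet a block $Q_j$. The cubes of $R$ that meet $P$ have total volume at most $C\eps/\Lambda^p$. Hence H\"older's inequality and \eqref{small} give
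\begin{equation}\label{budget}
h^{3-p}\sum_{e\subseteq R}l_e^p\le C\eps.
\end{equation}

\step{3}{Choose the walls in the target}
For a leg $e$ of $Q_j$, let $\xi_e$ be the coordinate along $e$, measured outwards from $Q_j$. By \eqref{B1} the function $\xi_e\circ a_j^{-1}\circ f$ attains on $e$ every value in $(\frac h3,\frac{2h}3)$. By \eqref{B2} the negative variations of these functions, summed over the legs of $Q_j$, are less than $h/100$. So there is a set of positive measure of values $\tau_j$ in this interval that are attained exactly once on each leg $e$, at a point $x_e$. Choose such a value and let $S_j=\partial B_j$ be the corresponding shell. By \eqref{B1} and \eqref{B3}, the points $x_e$ are the only points of $K$ that $f$ maps into $a_j(S_j)$.

The point $a_j^{-1}(f(x_e))\in S_j$ is within $h/100$ of $S_j\cap e$. A cut-off translation parallel to $S_j$ gives a diffeomorphism $\sigma_j$ with $|D\sigma_j|\le2$ and $\sigma_j(B_j)=B_j$, supported within $h/20$ of $S_j\cap K$, such that $b_j=a_j\circ\sigma_j$ satisfies
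$$
b_j(S_j\cap e)=f(x_e)\quad\text{for every leg }e,\qquad b_j=a_j\quad\text{on }Q_j(h/4).
$$

Next we cut the target into cubical \emph{cells} by the planes $\{y_i\in c_i+\delta\Z\}$, $i=1,2,3$. Put
$$
\mathcal N=(\R^3\setminus U)\cup\bigcup_ja_j(Q_j(h/4)).
$$
We take $\delta$ so small that every cell not contained in $\mathcal N$ lies in $\inte U(h)$ and misses all the sets $a_j(Q_j)$. By \eqref{banach} and \eqref{riemann} we can also arrange, for a set of $(c_1,c_2,c_3)$ of positive measure, that for every edge $e\subseteq R$
\begin{equation}\label{count}
f|_e\text{ and the curves }b_j|_{e\cap B_j}\text{ meet the planes at most }Cl_e/\delta\text{ times.}
\end{equation}

The \emph{walls} are these planes and the surfaces $a_j(S_j)$. A \emph{wall point} is a point of $K$ that $f$ maps into a wall. We choose the numbers $\tau_j$ and $c_i$ one after another, so that they give generic levels for all edges of $K'$ and avoid the crossing points found earlier. Then the wall points form a locally finite set that contains no vertex of $K'$. Every wall point $x$ is good. Its image lies on exactly one wall, which is flat near $f(x)$ and transversal to the $a_x$-image of the edge through $x$. Also, $x$ is the only point of $K'$ with image $f(x)$, since all such points are good. In the same way we arrange that the curves $b_j(e\cap B_j)$ cross the planes transversally, one plane at a time and not at their endpoints.

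\step{4}{Find a diffeomorphism that crosses the walls as $f$ does}
We show that there is a diffeomorphism $g$, supported in $U$ and as close to $f$ on $K'$ as we wish, such that
\begin{equation}\label{cross}
\begin{gathered}
g\text{ maps no point of $K$ other than a wall point into a wall, and}\\
g=a_x\text{ near every wall point }x.
\end{gathered}
\end{equation}
By Theorem~\ref{smooth} it is enough to find such a homeomorphism.

Let $U'=\{y:\dist(y,\R^3\setminus U)>\eta\}$, where $\eta\in(0,h/4)$ is chosen so that $\partial U'$ contains no wall point and no vertex of $K'$. The wall points and the vertices of $K'$ that lie in $U'$ are called \emph{special}. There are finitely many of them, and by Step~1 their images lie in $U'$. Let $\mathcal L$ be the set of lines of $K'$ that meet $\overline U$.

For a special point $x$ and $r>0$ we use local coordinates $y\mapsto x+rT_xy$ in the source and $y\mapsto a_x(x+rT_xy)$ in the target. We choose the linear isomorphism $T_x$ so that the lines of $K'$ through $x$ lie in the interior of the cone $\{|(y_1,y_2)|\le|y_3|/100\}$, except for its vertex. If $x$ is a wall point, we also require that the wall is $\{y_3=0\}$ near $f(x)$. The source and target \emph{boxes} of $x$ are the sets $[-2,2]^3$ in these coordinates.

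Through each special wall point we draw an \emph{auxiliary line} inside its cone. By Lemma~\ref{good} we may assume that the auxiliary lines are admissible and pairwise disjoint, that each meets $K'$ only at its own wall point, and that its image contains the image of no other special point.

Recall that a special point $x$ is the only point of $K'$ with image $f(x)$, and that $f$ is differentiable at $x$ along the grid lines. Together with Lemma~\ref{blow}, this gives the following for all small $r$, in local coordinates.
\begin{itemize}
\item The source boxes are pairwise disjoint and lie in $U'$, and so do the target boxes. If $x\in K$, its target box meets no wall except the one through $f(x)$, if there is one.
\item A line of $K'$ or an auxiliary line that does not pass through $x$ misses the source box of $x$, and its image misses the target box.
\item On the lines of $K'$ through $x$ we have $|f-\id|<1/100$ where $|y_3|\le1$. The rest of these lines is mapped outside $\Delta\cup V$.
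\item There is an admissible translate $\mu_x$ of $\partial\Delta$, by a vector shorter than $1/100$, on which $|f-\id|<1/100$. We call it the \emph{ring} of $x$.
\end{itemize}

Fix such an $r$. By (K2) we can displace each $\ell\in\mathcal L$ by an arbitrarily small vector $z_\ell$, so that $\ell+z_\ell$ is admissible and $f(\cdot+z_\ell)$ is arbitrarily close to $f$ on $\ell$. We choose these vectors in general position. Then for each $s\in(0,1]$ the lines $\ell+sz_\ell$ are disjoint from one another, from the auxiliary lines and from the rings. The displaced lines, the auxiliary lines and the rings close up to an admissible link. Let $g$ be a homeomorphism from (i) that is very close to $f$ on this link.

We now apply Lemma~\ref{cover} in local coordinates at the special points, one after another. At $x$, the lines $\ell_i$ are the displacements of the lines of $K'$ through $x$, the set $I$ is their part in $\{|y_3|\le1\}$, and $\mu=\mu_x$. The set $Y$ is the closure of the union of
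\begin{itemize}
\item $\R^3\setminus U'$ and all displaced lines, with $I$ removed,
\item the rings and auxiliary lines of the special points still to be treated after $x$,
\item the slabs, defined below, of the special points already treated.
\end{itemize}
Every part of $Y$ other than the rings is joined to infinity along the lines. Each ring in $Y$ links a line that misses the box of $x$: this is its auxiliary line, or one of the three lines at its vertex. Conditions (a) and (b) follow from the properties above, because earlier applications changed the images of the displaced lines only inside other target boxes.

We take $O$ very small. The new homeomorphism, again denoted by $g$, maps $I$ into the target box, and it equals $a_x$ on a thin \emph{slab}
$$
\Pi_x=[-\tfrac12,\tfrac12]^2\times[-\eta_x,\eta_x].
$$
Moreover $g(I)$ misses $V$ and can meet $\{y_3=0\}$ only in $\Delta_0$, where $g$ is the identity. So the only points of $I$ mapped into this plane are those of $I\cap\Delta_0$.

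It remains to return from the displaced lines to $K'$. For $s=0$ the lines $\ell+sz_\ell$ meet near $\overline{U'}$ only at special points. So, outside the slabs and near $\overline{U'}$, they form an isotopy of disjoint arcs for $s\in[0,1]$, whose endpoints on the slabs slide along the upper and lower faces. Extend it to an ambient isotopy with speed of order $\max|z_\ell|$ that preserves both halves of each slab and is the identity near their middle planes. Cut it off in a thin collar outside $\overline{U'}$ that contains no wall point and no vertex of $K'$. Its final mapping $\Phi$ keeps each point of $K'\cap\Pi_x$ in its half of $\Pi_x$. It moves every other point of $K'$ slightly, either onto its displaced line or to a point outside $U'$.

Consequently $g\circ\Phi$ is close to $f$ on $K'$, provided that $r$ was small, and it equals $a_x$ near each special point $x$. In the box of a special wall point $x$, only the point $x$ of $K$ is mapped into a wall. Away from the wall points, $f(K)$ has positive distance from the walls. Thus $g\circ\Phi$ satisfies \eqref{cross}, provided that the displacements and the error on the link were small enough.

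\step{5}{Make the mapping affine on the blocks}
Take $g$ from Step~4 so close to $f$ that $|a_j^{-1}\circ g-a_j^{-1}\circ f|<h/100$ on $K'$ for all $j$. Define $\iota=g^{-1}\circ b_j$ on $S_j$. This is a smooth embedding of $\bigcup_jS_j$ into $U$. By \eqref{cross} it is transversal to $K$ and satisfies condition (a) of Lemma~\ref{sphere}, with $\iota(S_j\cap e)=x_e$.

Let us check condition (b). Let $\mathcal C$ be the cage of $Q_j$ and let $\pi\colon\mathcal C\to S_j$ be the push described in Section~\ref{shells}. By \eqref{B1} and \eqref{B3}, the part of $a_j^{-1}(g(K))$ in $Q_j(2h/3)$ lies within $h/50$ of $K$, and $|a_j^{-1}\circ g-\id|<h/50$ on $\mathcal C$. Linear homotopies therefore show that in $\R^3\setminus g(K)$
$$
b_j\circ\pi=a_j\circ\pi\simeq a_j|_{\mathcal C}\simeq g|_{\mathcal C}.
$$
Applying $g^{-1}$, we get $\iota\circ\pi\simeq\id|_{\mathcal C}\simeq\pi$ in $\R^3\setminus K$. This is (b), since $S_j\setminus K$ deformation retracts onto $\pi(\mathcal C)$.

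Let $\Xi$ be given by Lemma~\ref{sphere}. Then $g\circ\Xi=b_j$ on $S_j$, and hence $g\circ\Xi$ maps $B_j$ onto $b_j(B_j)$. We replace it by $b_j$ on each $B_j$. The result is a homeomorphism which maps every edge $e$ into $g(e)\cup\bigcup_jb_j(e\cap B_j)$ and is a diffeomorphism outside a thin neighborhood of the shells. The parts of $K$ in this neighborhood are mapped near the points $f(x_e)$, which lie on none of the planes. So we can smooth the mapping there by Theorem~\ref{smooth} without creating new crossings.

We obtain a diffeomorphism $g_1$, supported in $U$, that equals $a_j$ on $Q_j(h/4)$. By \eqref{count} and \eqref{cross}, for every edge $e\subseteq R$ the arc $g_1(e)$ meets the planes at most $Cl_e/\delta$ times. All these crossings are transversal and lie in the interiors of faces of cells.

\step{6}{Shorten the edges and estimate the error}
Apply Lemma~\ref{tight} to the arcs $g_1(e)$, $e\subseteq R$, in every cell not contained in $\mathcal N$. Let $\Psi$ be the composition of the resulting diffeomorphisms and put $g_2=\Psi\circ g_1$. By the choice of $\delta$ we have $g_2=a_j$ on $Q_j$ and $g_2=\id$ outside $U(h)$. The part of $g_1(e)$ in $\mathcal N$ has length at most $l_e$, because $g_1$ is given there by $a_j$ or by $\id=f$. Since $l_e>0$, we may absorb the errors from Lemma~\ref{tight}, and we get
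$$
\haus(g_2(e))\le Cl_e\quad\text{for every edge }e\subseteq R.
$$
Lemma~\ref{fill} and \eqref{budget} now give $u\in\Diff$ with $u=g_2$ outside $R$ and
$$
\int_R|Du|^p\le C\eps.
$$
By \eqref{small} we also have
$$
\int_R|Df|^p\le\int_{\Omega\setminus P}|Df|^p+\Lambda^p\Bigl|P\setminus\bigcup_jQ_j\Bigr|\le C\eps.
$$
On the blocks, the choice of $h$ gives
$$
\sum_j\int_{Q_j}|Du-Df|^p\le\eps+C\int_{\Omega\setminus P}|Df|^p+C\Lambda^p|P(Mh)\setminus P|\le C\eps.
$$
Outside $U(h)$ both $u$ and $f$ are the identity. Hence $\int_\Omega|Du-Df|^p\le C\eps$.
\end{proof}

\section{Model with an intrinsic class of deformations}

\begin{proof}[Proof of Theorem \ref{model}]
We start with two observations. First, let $f\in\mathcal A$ and let $u_k\in\Diff$ be given by Theorem~\ref{main}. Along a subsequence $J_{u_k}\to J_f$ a.e., and all these positive functions have integral $|\Omega|$. By Scheff\'e's lemma, $J_{u_k}\to J_f$ in $L^1(\Omega)$.

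Second, suppose that the Jacobians of $u_k\in\Diff$ satisfy
\begin{equation}\label{equi}
\{J_{u_k}\}\text{ is equiintegrable},\qquad\lim_{s\to0+}\sup_k|\{x\in\Omega:J_{u_k}(x)<s\}|=0.
\end{equation}
The argument of de la Vall\'ee Poussin, applied at $0$ and at $\infty$, gives a function $\tilde\varphi$ satisfying \eqref{phi} with $\sup_k\int_\Omega\tilde\varphi(J_{u_k})<\infty$.

(a) If $f\in\mathcal A$, the sequence from the first observation satisfies \eqref{equi}, because $J_f>0$ a.e. So $f$ belongs to the class of \cite{CDH} for $\tilde\varphi$ and a large $C_0$. The converse follows from Theorem~\ref{CDH} and Proposition~\ref{nec}.

(b) Let $f_k\in\mathcal A$ have bounded energy. After passing to a subsequence, $f_k\rightharpoonup f$ in $W^{1,p}$. By the first observation there are $u_k\in\Diff$ with
$$
\|u_k-f_k\|_{W^{1,p}(\Omega)}+\|J_{u_k}-J_{f_k}\|_{L^1(\Omega)}<\frac1k.
$$
By \eqref{phi} the Jacobians $J_{f_k}$ have the two properties in \eqref{equi}. Then so do $J_{u_k}$, since each $J_{u_k}$ is bounded away from $0$ and
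$$
|\{J_{u_k}<s\}|\le|\{J_{f_k}<2s\}|+\frac1{ks}.
$$
We apply Theorem~\ref{CDH}, with $\tilde\varphi$, and Proposition~\ref{nec} to the sequence $u_k\rightharpoonup f$. They show that $f\in\mathcal A$ and that $J_{u_k}\rightharpoonup J_f$ in $L^1(\Omega)$. Hence $J_{f_k}\rightharpoonup J_f$, and convexity gives $E(f)\le\liminf_kE(f_k)$. Since $\id\in\mathcal A$, the minimum is attained.
\end{proof}

\section{Counterexample to the sufficiency of linking numbers}

\begin{proof}[Proof of Theorem \ref{example}]
Let $c\subseteq\Omega$ be a round circle and let $T\subseteq\Omega$ be a thin closed round tube around it. Moving points radially in the normal discs, we obtain a diffeomorphism $d\colon\R^3\setminus c\to\R^3\setminus T$ which is the identity outside a slightly larger tube and satisfies $|Dd|\le C'/\dist(\cdot,c)$ near $c$.

The set $T'=S^3\setminus\inte T$ is a solid torus. Let $\iota\colon T'\to S^3$ be an orientation-preserving smooth embedding onto a tubular neighborhood of a trefoil, with zero framing. Such an embedding preserves the linking numbers of curves in $T'$ (see \cite{Ro}). Any two orientation-preserving smooth embeddings of a ball are ambient isotopic, so we may assume that $\iota$ is the identity near the ball $S^3\setminus\Omega$.

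Put $f=\iota\circ d$. This mapping is bounded, and $|Df|\le C''/\dist(\cdot,c)$ near $c$. Hence $f\in\Wid$ for all $p<2$. Outside $c$ it is smooth and injective, it has positive Jacobian, and it preserves linking numbers.

Consider the small circles around $c$ in its normal discs. For any weight, almost all of them are admissible. The mapping $d$ sends such a circle $L$ to a curve isotopic to the core of $T'$, so $f(L)$ is a trefoil. If a homeomorphism $g$ is close enough to $f$ on $L$, then $g(L)$ lies in a tubular neighborhood of this trefoil and winds once around it. Thus $g(L)$ is a satellite of the trefoil and is knotted (see \cite[Section 4.D]{Ro}). This is impossible, since $L$ is unknotted. So $f$ does not preserve links, and Proposition~\ref{nec} finishes the proof.
\end{proof}

\end{document}
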